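\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\Ab}{\mathbf A}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\mathcal D}
\newcommand{\tb}{\boldsymbol\tau}
\newcommand{\tO}{\widetilde O}
\newcommand{\Hi}{H_{\rm int}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\numberwithin{equation}{section}

\title[The second critical field]{The Ginzburg-Landau energy across the
second critical field and the location of $H_{C_2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional Ginzburg-Landau functional for a large
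parameter $\kappa$ and an applied field $H$ near the second critical field.
We expand the ground state energy uniformly across the transition from
surface to bulk superconductivity. At $H=\kappa$ the remainder is
$O(\kappa^{-2})$, in place of the $o(\kappa)$ of Fournais and Kachmar. We then
locate the transition. It occurs at a distance of order $\kappa^{-2}$ from
$H=\kappa$, given by an explicit sawtooth function of the flux. Above this
field, minimizers decay exponentially away from the boundary. Below it, they
have the Abrikosov density.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^2$ be a bounded, simply connected domain with $C^\infty$
boundary, and let $k$ be the curvature of $\partial\Omega$. For
$(\psi,\Ab)\in H^1(\Omega;\C)\times H^1(\Omega;\R^2)$ and $D\subset\Omega$, the
Ginzburg-Landau energy is
\begin{equation}\label{GL}
\mathcal E(\psi,\Ab;D)=\int_D\Big(|(\nabla-i\kappa H\Ab)\psi|^2-\kappa^2|\psi|^2
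+\frac{\kappa^2}2|\psi|^4+(\kappa H)^2|\curl\Ab-1|^2\Big)dx .
\end{equation}
Here $\kappa$ is the Ginzburg-Landau parameter and $H$ is the applied field.
Minimizers and critical points always refer to $D=\Omega$, and
$C_0(\kappa,H)$ denotes the minimal energy.

For large $\kappa$, superconductivity disappears at the third critical field
$H_{C_3}\sim\kappa/\Theta_0$, where $\Theta_0\approx0.59$. Below $H_{C_3}$ it
is at first confined to a boundary layer. The second critical field
$H_{C_2}\sim\kappa$ is the field at which it enters the bulk. This paper
concerns the energy near $H_{C_2}$ and the value of $H_{C_2}$ itself.

\subsection{Earlier results}
Following work of Pan \cite{Pa} on the surface regime, and of Sandier-Serfaty
\cite{SS} and Aftalion-Serfaty \cite{AS} on the bulk regime, Fournais and
Kachmar \cite[Theorem~1.2]{FK} proved the following. If $H/\kappa\to1$, then for
every minimizer and every smooth $D\subset\Omega$,
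\begin{equation}\label{FK}
\mathcal E(\psi,\Ab;D)=-E_1|\overline D\cap\partial\Omega|\kappa
-E_2|D|[\kappa-H]_+^2+o\big(\kappa+[\kappa-H]_+^2\big).
\end{equation}
Here $[x]_+=\max(x,0)$, and $E_1,E_2>0$ are universal constants. The bulk term
in \eqref{FK} is lost in the remainder unless $\kappa-H$ is at least of order
$\sqrt\kappa$. Kachmar \cite{Ka} found the local averages of $|\psi|^2$ for
$\sqrt\kappa\ll\kappa-H\ll\kappa$. On the other side, Almog \cite{Al} proved
decay away from the boundary for $H-\kappa\gg\kappa^{-1}\ln\kappa$. In between,
\cite{FH2} and \cite[Theorem~1.4]{FK} give upper bounds on $|\psi|$, which do
not decide whether the bulk is superconducting.

For a fixed ratio $H/\kappa\in(1,\Theta_0^{-1})$, Correggi and Rougerie
\cite{CR1,CR2,CR3} obtained the curvature correction to the energy. They
express $C_0$ through one-dimensional problems up to
$O(\kappa^{-1}(\ln\kappa)^C)$, and they compute the degree of $\psi$ on
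$\partial\Omega$ up to $O(\kappa^{3/4}(\ln\kappa)^C)$. As explained in
\cite[Remark~2.2]{CR2}, their decay estimates and the positivity of their cost
function both rely on $H/\kappa>1$.

The constant $E_2$ is defined in \eqref{E2} below. By the recent preprint
\cite{DS}, it is the value given by the triangular lattice. We do not use this
fact.

\subsection{Main results}
In Section~\ref{sec-1D} we define a universal constant $\gamma_0>0$ and smooth
functions $e_0,e_1,e_2,e_3,\xi_0,\xi_1$ and $m>0$ of
$\lambda\in(\Theta_0,1+\gamma_0]$. They come from an ordinary differential
equation on the half-line and do not depend on $\Omega$. Unless an argument is
shown, they are evaluated at $\lambda=\kappa/H$. Put
\[
N=N(\kappa,H)=\frac{|\Omega|\kappa H-\xi_0|\partial\Omega|\sqrt{\kappa H}}{2\pi}-\xi_1 .
\]

\begin{thm}\label{thm-energy}
Fix $\lambda_0\in(\Theta_0,1)$. There is $C>0$ such that, as $\kappa\to\infty$
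and uniformly for $\lambda_0\le\kappa/H\le1+\gamma_0$,
\begin{multline}\label{main}
C_0(\kappa,H)=e_0|\partial\Omega|\sqrt{\kappa H}+2\pi e_1-E_2|\Omega|[\kappa-H]_+^2\\
+\frac1{\sqrt{\kappa H}}\Big(e_2\int_{\partial\Omega}k^2-e_3|\partial\Omega|
+\frac{4\pi^2m}{|\partial\Omega|}\dist(N,\Z)^2\Big)+O(r),
\end{multline}
where
\[
r=\kappa^{-2}+\kappa^{-1}(\ln\kappa)^C[\kappa-H]_+^2+\kappa^{-1}[\kappa-H]_+^3 .
\]
If moreover $H\ge\kappa-\kappa^{-2/3}$, then no minimizer vanishes on
$\partial\Omega$, and
\begin{equation}\label{degree}
|\deg(\psi,\partial\Omega)-N|\le\tfrac12+C\kappa^{-1}.
\end{equation}
\end{thm}

Comparison with \eqref{FK} at $H=\kappa$ shows that $e_0(1)=-E_1$. For
$|\kappa-H|\ll\kappa^{1/3}$, the expansion gives
\begin{equation}\label{simple}
C_0(\kappa,H)=-E_1|\partial\Omega|\kappa-E_1'|\partial\Omega|(\kappa-H)+2\pi e_1(1)
-E_2|\Omega|[\kappa-H]_+^2+o(1),
\end{equation}
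with a universal constant $E_1'>0$. The second line of \eqref{main} and the
estimate \eqref{degree} also sharpen \cite{CR2} for fixed $H/\kappa>1$. The
term $\dist(N,\Z)^2$ is a nonlinear counterpart, for general domains, of the
oscillating term in the lowest magnetic Neumann eigenvalue of a disc (see
\cite[Chapter~5]{FH3}).

The local formula \eqref{FK} is improved as follows.

\begin{thm}\label{thm-local}
Let $D=\widetilde D\cap\Omega$, where $\widetilde D\subset\R^2$ is open and has
a smooth boundary transversal to $\partial\Omega$. In the range of
Theorem~\ref{thm-energy}, every minimizer satisfies
\[
\mathcal E(\psi,\Ab;D)=-E_1|\overline D\cap\partial\Omega|\kappa-E_2|D|[\kappa-H]_+^2
+O\big(1+|\kappa-H|+\kappa^{-1}[\kappa-H]_+^3\big).
\]
The same expansion holds for $-\frac{\kappa^2}2\int_D|\psi|^4dx$.
\end{thm}

By \eqref{simple}, the term $|\kappa-H|$ cannot be removed from this remainder.

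Both theorems rest on a pointwise bound. Fix $x_*\in\Omega$, and define the
\emph{internal field} of a critical point by
\[
\Hi=H\curl\Ab(x_*)+\frac{|\psi(x_*)|^2}{2\kappa}.
\]
This is the combination that is constant in Abrikosov's formal solution
\cite{Ab}.

\begin{thm}\label{thm-decay}
There is $C>0$ such that, for large $\kappa$ and $\kappa/2\le H\le2\kappa$,
every critical point satisfies $|\Hi-H|\le C\kappa^{-1}(1+[\kappa-H]_+)$ and
\[
|\psi(x)|^2\le C\Big[1-\frac{\Hi}\kappa\Big]_++Ce^{-\kappa\dist(x,\partial\Omega)/C},
\qquad x\in\Omega .
\]
\end{thm}

Unlike the rate in an Agmon estimate, this decay rate does not degenerate at
the transition. For minimizers we can compute $\Hi$, and this locates the
transition. Let $\vartheta(\kappa)\in[-\frac12,\frac12)$ be congruent to
$N(\kappa,\kappa)$ modulo $1$, and put
\[
H_*(\kappa)=\kappa+\frac{2\pi m(1)}{|\partial\Omega|}\,\frac{\vartheta(\kappa)}{\kappa^2}.
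\]
We stay away from the jumps of $\vartheta$ by assuming
\begin{equation}\label{nonres}
|\vartheta(\kappa)|\le\tfrac12-\kappa^{-1}\ln\kappa ,
\end{equation}
which excludes a set of $\kappa$ of density zero.

\begin{thm}\label{thm-Hc2}
There is $C>0$ such that the following holds for all minimizers as
$\kappa\to\infty$ subject to \eqref{nonres}, with
$\delta_\kappa=\kappa^{-3}(\ln\kappa)^C$.
\begin{enumerate}
\item If $H_*+\delta_\kappa\le H\le2\kappa$, then
$|\psi(x)|\le Ce^{-\kappa\dist(x,\partial\Omega)/C}$ in $\Omega$.
\item If $\delta_\kappa\le H_*-H\ll\kappa$, then for all squares
$Q\subset\Omega$ of side length $\gg\kappa^{-1}$ with
$\dist(Q,\partial\Omega)\ge3\kappa^{-1}(\ln\kappa)^2$,
\[
\frac1{|Q|}\int_Q|\psi|^{2j}dx=(2E_2+o(1))\Big(\frac{H_*-H}\kappa\Big)^j,\qquad j=1,2 .
\]
\end{enumerate}
\end{thm}

This dichotomy leads to a definition of the second critical field. Fix a
nonempty open set $D\Subset\Omega$ and an exponent $p\ge2$. Call a minimizer
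\emph{normal in the bulk} if $\|\psi\|_{L^\infty(D)}\le\kappa^{-p}$. Among the
fields $H\in[\kappa-\sqrt\kappa,2\kappa]$, let $H_{C_2}^-$ be the infimum of
those admitting such a minimizer. Let $H_{C_2}^+$ be the supremum of those
admitting a minimizer that is not normal in the bulk.

\begin{corol}\label{cor-Hc2}
For all large $\kappa$,
\[
|H_{C_2}^\pm-\kappa|\le\frac{\pi m(1)}{|\partial\Omega|\kappa^2}+\delta_\kappa .
\]
If $\kappa$ also satisfies \eqref{nonres}, then
\[
H_{C_2}^\pm=\kappa+\frac{2\pi m(1)}{|\partial\Omega|}\,\frac{\vartheta(\kappa)}{\kappa^2}
+O\big(\kappa^{-3}(\ln\kappa)^C\big).
\]
\end{corol}

In particular the order $\kappa^{-2}$ is exact, and
$\kappa^2(H_{C_2}^\pm-\kappa)$ has no limit. The shift has a simple origin. The
degree of $\psi$ is an integer while its preferred value $N$ in general is not.
The boundary layer therefore carries a small net current, which changes the
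field in the bulk.

We do not optimize the logarithmic factors. We also obtain no surface term for
a fixed ratio $H/\kappa<1$, where $r$ is of order $\kappa^2$.

Section~\ref{sec-prel} introduces the two limiting problems.
Theorem~\ref{thm-decay} is proved in Section~\ref{sec-decay}.
Sections~\ref{sec-ub} and \ref{sec-lb} contain the upper and lower bounds, which
are combined in Section~\ref{sec-proofs}. Section~\ref{sec-Hc2} treats the
second critical field.

\section{Preliminaries}\label{sec-prel}

\subsection{Rescaling and a priori estimates}
We use the parameters
\[
\eps=\frac1{\sqrt{\kappa H}},\quad\lambda=\frac\kappa H,\quad\gamma=\lambda-1,\quad
\mu=\gamma_++\eps^2,\quad L=\frac{|\partial\Omega|}\eps,\quad T=(\ln\eps)^2 ,
\]
where $\gamma_+=[\gamma]_+$. Note that $\gamma^2/(\lambda\eps^2)=(\kappa-H)^2$.
Throughout, $\eps$ is small and constants $C$ are independent of $\kappa$ and
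$H$. We write $x\lesssim y$ if $x\le C|\ln\eps|^Cy$, and $x=\tO(y)$ if
$|x|\lesssim y$. A quantity is $O(\eps^\infty)$ if it is $O(\eps^p)$ for every
$p$. The exponent in $r$ is taken so large that all the errors $\tO(\mu^2L)$
below are $O(r)$.

Let $\Omega_\eps=\eps^{-1}\Omega$ and $d(x)=\dist(x,\partial\Omega_\eps)$. Put
$u(x)=\psi(\eps x)$, $a(x)=\eps^{-1}\Ab(\eps x)$, $B=\curl a$ and
$\nabla_a=\nabla-ia$. The energy becomes
\[
\mathcal E(u,a)=\int_{\Omega_\eps}\mathfrak e(u)+\mathcal M,\qquad
\mathfrak e(u)=|\nabla_au|^2-\lambda|u|^2+\frac\lambda2|u|^4,\qquad
\mathcal M=\eps^{-2}\int_{\Omega_\eps}(B-1)^2 .
\]
Let $j_a(u)={\rm Im}(\bar u\nabla_au)$ and
$\nabla^\perp=(-\partial_2,\partial_1)$. Critical points are smooth in a
suitable gauge and solve
\begin{equation}\label{GLeq}
-\nabla_a^2u=\lambda(1-|u|^2)u,\qquad-\nabla^\perp B=\eps^2j_a(u),
\end{equation}
with $\nu\cdot\nabla_au=0$ and $B=1$ on $\partial\Omega_\eps$, where $\nu$ is
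the inward normal. For $\frac12\le\lambda\le2$ they satisfy (see \cite{FH1} or
\cite[Lemmas~2.1 and~2.2]{FK})
\begin{equation}\label{apriori}
|u|\le1,\qquad|\nabla_au|\le C,\qquad|B-1|\le C\eps^2d\le C\eps .
\end{equation}

As in \cite{SS,AS}, we use the Bogomolny factorization. Let
$\DD=(\partial_1-ia_1)+i(\partial_2-ia_2)$, with formal adjoint $\DD^*$. Direct
computation gives $\DD^*\DD=-\nabla_a^2-B$ and
\begin{equation}\label{bogo}
|\nabla_au|^2=|\DD u|^2+B|u|^2+\curl j_a(u),\qquad
\big|j_a(u)-\tfrac12\nabla^\perp|u|^2\big|=|u|\,|\DD u| .
\end{equation}
For $a=0$ we write $\bar\partial=\partial_1+i\partial_2$ and $j(u)$ in place of
$\DD$ and $j_a(u)$.

\subsection{The limiting boundary problem}\label{sec-1D}
For $\lambda>0$ and $\xi\in\R$, let
\[
e(\lambda,\xi)=\inf_f\int_0^\infty\Big(f'^2+(t-\xi)^2f^2-\lambda f^2+\frac\lambda2f^4\Big)dt .
\]
We recall some facts from \cite[Sections~3.2 and~14.2]{FH3}. The lowest Neumann
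eigenvalue $\mu_1(\xi)$ of $-\partial_t^2+(t-\xi)^2$ on $\R_+$ has minimum
$\Theta_0$, and $\liminf_{|\xi|\to\infty}\mu_1(\xi)=1$. If
$\lambda\le\mu_1(\xi)$, then $e=0$. If $\lambda>\mu_1(\xi)$, then $e<0$ and
there is a unique positive minimizer $f=f_{\lambda,\xi}$. It satisfies $f\le1$
and
\begin{equation}\label{ode}
-f''+(t-\xi)^2f=\lambda(1-f^2)f,\qquad f'(0)=0 .
\end{equation}
By convexity in $f^2$, it is the only positive solution of finite energy. The
Neumann operator
\[
\mathcal L=-\partial_t^2+(t-\xi)^2-\lambda+3\lambda f^2
\]
has compact resolvent. It is strictly positive, because $f$ is a positive zero
mode of $\mathcal L-2\lambda f^2$. Hence $f$ and $e$ are smooth in
$(\lambda,\xi)$ where $e<0$, and $\partial_\xi e=-2\int(t-\xi)f^2$.

The functions $F_0$ and $f^2-F_0$ in the next lemma are, up to sign
conventions, the potential and cost functions of \cite{CR1}.

\begin{lem}\label{lem-1D}
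For $\Theta_0<\lambda\le1$, the function $e(\lambda,\cdot)$ has a unique minimum
point $\xi_0(\lambda)$. For some $\gamma_0\in(0,1)$, $\xi_0$ extends smoothly to
$(\Theta_0,1+\gamma_0]$ as a solution of $\partial_\xi e=0$, with the following
properties. Put
\[
f=f_{\lambda,\xi_0},\qquad m=\tfrac12\partial_\xi^2e(\lambda,\xi_0),\qquad
F_0(t)=2\int_t^\infty(t'-\xi_0)f(t')^2dt' .
\]
Then $m>0$, $F_0(0)=0$, $F_0>0$ on $(0,\infty)$, and $f^2-F_0>0$ on $[0,1]$.
Moreover $|f'+tf|\le Cf$ on $\R_+$, locally uniformly in $\lambda$.
\end{lem}

\begin{proof}
Let $\xi_0$ be any point with $e<0$ and $\partial_\xi e=0$. Then
$F_0(0)=F_0(\infty)=0$, and $F_0$ first increases and then decreases. So $F_0>0$
on $(0,\infty)$. By \eqref{ode}, the function $\omega_0=f'+(t-\xi_0)f\in L^2$
solves $-\omega_0'+(t-\xi_0)\omega_0=(\gamma-\lambda f^2)f$. Therefore
\begin{equation}\label{omega0}
\omega_0(t)=\int_t^\infty e^{\frac12(t-\xi_0)^2-\frac12(t'-\xi_0)^2}
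\big(\gamma-\lambda f(t')^2\big)f(t')\,dt' .
\end{equation}
For large $t$, $f$ is convex and hence decreasing, so \eqref{omega0} gives
$|f'+tf|\le Cf$.

Now let $\Theta_0<\lambda\le1$. From $\int(t-\xi)^2f_{\lambda,\xi}^2\le\int
f_{\lambda,\xi}^2$ and $f_{\lambda,\xi}\le1$ we get $\int f_{\lambda,\xi}^2\le6$.
Thus $e\ge-6[\lambda-\mu_1(\xi)]_+$, and $e(\lambda,\cdot)$ attains a negative
minimum at some $\xi_0$. By \eqref{omega0}, $\omega_0<0$. The function
$K_0=f^2-F_0$ has derivative $2f\omega_0$ and vanishes at infinity, so $K_0>0$.
For real $y\in C_c^\infty([0,\infty))$, integration by parts shows that the
energy of $fy$ at $\xi=\xi_0+\eta$ equals
\[
e(\lambda,\xi_0)+\int_0^\infty\Big(f^2(y'^2+\eta^2y^2)-2\eta F_0yy'
+\frac\lambda2f^4(1-y^2)^2\Big)dt .
\]
The integral is at least
\[
\int_0^1\Big(K_0\eta^2y^2+\frac\lambda2f^4(1-y^2)^2\Big)dt\ge C^{-1}\min(\eta^2,1).
\]
The functions $fy$ are dense in the form domain, so the minimum is unique and
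nondegenerate. The implicit function theorem and continuity give the remaining
assertions.
\end{proof}

From now on $\xi=\xi_0$ in $f$ and $\mathcal L$. Put $P(t)=t^2/2-\xi_0t$ and
\[
h_1=-f'-2(t-\xi_0)Pf,\qquad h_2=2(t-\xi_0)f,\qquad f_i=\mathcal L^{-1}h_i .
\]
For large $t$ we have $\mathcal L(t^3f)\ge t^3f\ge C^{-1}|h_i|$. The maximum
principle gives $|f_i|\le C(1+t)^3f$, and the equation then yields
\begin{equation}\label{corr}
|f_i|+|f_i'|+|f_i''|\le C(1+t)^5f .
\end{equation}
Consider the quadratic form
\[
q(c,\eta)=\int_0^\infty\Big((\eta-cP)^2f^2-(ch_1+\eta h_2)(cf_1+\eta f_2)\Big)dt .
\]
Since $f_2=\partial_\xi f$, the coefficient of $\eta^2$ is $m$. We define $e_2$
and $\xi_1$ by completing the square,
\begin{equation}\label{q}
q(c,\eta)=e_2c^2+m(\eta-\xi_1c)^2 .
\end{equation}
The remaining coefficients are $e_0=e(\lambda,\xi_0)=-\frac\lambda2\int f^4$ and
\[
e_1=-\int_0^\infty t\Big(f'^2+\xi_0(t-\xi_0)f^2-\lambda f^2+\frac\lambda2f^4\Big)dt,
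\qquad e_3=\frac14\int_0^\infty F_0^2\,dt .
\]
The coefficient $e_1$ is the one found in \cite{CR3}. The constant in
\eqref{simple} is
$E_1'=-\frac d{d\lambda}(\lambda^{-1/2}e_0)=\int(f^2-\frac34f^4)$ at $\lambda=1$.

\subsection{The limiting bulk problem}
Let $\Ab_0(x)=\frac12(-x_2,x_1)$ and $z=x_1+ix_2$. For $a=\Ab_0$ the operator
$\DD$ is $\DD_0=\bar\partial+z/2$. It commutes with the magnetic translations
$\mathcal T_yv(x)=e^{i\Ab_0(y)\cdot x}v(x-y)$. For $R^2\in2\pi\mathbb N$, let
$L_R$ be the finite dimensional space of solutions of $\DD_0v=0$ that are
invariant under $\mathcal T_{(R,0)}$ and $\mathcal T_{(0,R)}$. Put
$K_R=(-R/2,R/2)^2$ and $W(v)=\frac12|v|^4-|v|^2$. By \cite[Theorems~1 and~2]{AS}
(see also \cite[Section~2.3]{FK}),
\begin{equation}\label{E2}
-E_2=\lim_{R\to\infty}\ \min_{v\in L_R}\frac1{R^2}\int_{K_R}W(v).
\end{equation}

The projection $\Pi$ on the lowest Landau level has the kernel
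$\frac1{2\pi}e^{i\Ab_0(y)\cdot x-|x-y|^2/4}$. It is bounded on $L^1$ and
$L^\infty$, it commutes with $\mathcal T_y$, and $\DD_0\Pi=0$. For
$h\in C_c^\infty(\R^2)$, an integration by parts gives
\[
\Pi h(0)-h(0)=\int_{\R^2}\frac{e^{-|z|^2/4}}{2\pi z}\,\DD_0h\,dx .
\]
By magnetic translation, $\Pi v=v$ for bounded $v\in\ker\DD_0$, and
$\|h-\Pi h\|_1\le C\|\DD_0h\|_1$. By mollification, this bound extends to
compactly supported $h$ for which $\DD_0h$ is a measure. Since $W$ is locally
Lipschitz, we obtain the next lemma. It is a form of the device of cutting off
and projecting, used for instance in \cite{ABN}.

\begin{lem}\label{lem-exchange}
Let $U$ be a bounded open set with piecewise smooth boundary. Let $v_1,v_2$ be
bounded by $M$ on $\R^2$ and Lipschitz on $U$, and put
$p=\Pi(\mathbf 1_U(v_2-v_1))$. Then
\[
\Big|\int_{\R^2}\big(W(v_1+p)-W(v_1)\big)-\int_U\big(W(v_2)-W(v_1)\big)\Big|
\le C_M\Big(|\partial U|+\int_U|\DD_0(v_2-v_1)|\Big).
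\]
\end{lem}

\begin{lem}\label{lem-ground}
For every such $U$ there is $v_U\in\ker\DD_0$, bounded on $\R^2$ by a universal
constant, with $\int_UW(v_U)=-E_2|U|$. Moreover, every Lipschitz function $v$ on
$U$ with $|v|\le M$ satisfies
\begin{equation}\label{Ablow}
\int_UW(v)\ge-E_2|U|-C_M\Big(|\partial U|+\int_U|\DD_0v|\Big).
\end{equation}
\end{lem}

\begin{proof}
Let $v_R$ be a minimizer in \eqref{E2}. On magnetically periodic functions,
$\Pi$ acts as the orthogonal projection onto $L_R$. So the Euler-Lagrange
equation is $\Pi(|v_R|^2v_R)=v_R$. Pair it with $\chi v_R$, where
$\chi=e^{-\delta|x-x_0|}$ and $0<\delta\le1$. This gives
\[
\int_{\R^2}\chi|v_R|^2=\int_{\R^2}\chi|v_R|^4+\big\langle|v_R|^2v_R,[\Pi,\chi]v_R\big\rangle .
\]
We have $|\chi(x)-\chi(y)|\le\delta|x-y|e^{|x-y|}\min(\chi(x),\chi(y))$. By
Young's inequality the last term is at most $C\delta\int\chi|v_R|^4$ in modulus.
Fixing $\delta$ small, we get $\int\chi|v_R|^4\le C$. Hence
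$|v_R(x_0)|=|\Pi v_R(x_0)|\le C$.

The continuous periodic function $y\mapsto\int_UW(\mathcal T_yv_R)$ takes its
mean value $|U|R^{-2}\int_{K_R}W(v_R)$ at some $y_R$. By Montel's theorem, a
subsequence of $\mathcal T_{y_R}v_R$ converges locally uniformly. Its limit
$v_U$ has the stated properties.

Let $h$ be bounded with compact support. The function $\mathcal T_{y_R}v_R$
minimizes $\int_{K_R}W$ on $\mathcal T_{y_R}L_R$. Sum the images of $\Pi h$
under the group of translations that defines this space. The sum belongs to the
space, and differs from $\Pi h$ by $O(e^{-R})$ on $K_R$. Use it as a
perturbation and let $R\to\infty$. By dominated convergence,
$\int_{\R^2}(W(v_U+\Pi h)-W(v_U))\ge0$. Lemma~\ref{lem-exchange} with
$(v_1,v_2)=(v_U,\mathbf 1_Uv)$ now gives \eqref{Ablow}.
\end{proof}

\section{The $L^\infty$-bound with uniform decay}\label{sec-decay}

The blow-up arguments of \cite{FH2,FK} exploit the component of the cubic term
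in the lowest Landau level. We use the same mechanism in a weighted estimate.

Let $(u,a)$ be a critical point, with $\frac12\le\lambda\le2$. Put
\[
w=\DD u,\qquad V=\lambda-B-\frac{\eps^2}2|u|^2,\qquad
V_*=V(x_*/\eps)=\frac{\kappa-\Hi}H .
\]
With $\lambda'=\lambda-\eps^2/2$, equations \eqref{GLeq} and \eqref{bogo} give
\begin{equation}\label{system}
\DD^*w=(V-\lambda'|u|^2)u,\qquad|\nabla V|=\eps^2|u||w| .
\end{equation}
Theorem~\ref{thm-decay} is contained in the next statement.

\begin{prop}\label{prop-decay}
We have
\begin{gather}
|u|^2+|\nabla_au|^2+\eps^{-1}|V-V_*|\le C\big([V_*]_++e^{-d/C}\big),\label{dec1}\\
|V_*-\gamma|+|B-1|\le C(\eps^2+\eps\gamma_+),\qquad[V_*]_+\le2[\gamma+C\eps^2]_+,\label{dec2}\\
|w|\le C[V_*]_+^{3/2}+O(\eps^\infty)\quad\text{in }\{d\ge T\}.\label{dec3}
\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1: a pointwise bound for $w$.}
Let $d(x)>1$, and let $\mathbb B$ be the unit disc centered at $x$. Solve
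$\Delta\phi=B$ in $\mathbb B$ with $\phi=0$ on $\partial\mathbb B$. Since
$\frac12\le B\le2$, we have $-\frac12\le\phi\le0$ and $\phi(x)\le-\frac18$. In
the gauge $a=\nabla^\perp\phi$ we have
$\DD^*=-e^\phi(\partial_1-i\partial_2)e^{-\phi}$. The Cauchy-Pompeiu formula for
$e^{-\phi}\bar w$ gives
\[
|w(x)|\le\frac{e^{-1/8}}{2\pi}\int_{\partial\mathbb B}|w|
+\int_{\mathbb B}\frac{|\DD^*w(y)|}{|x-y|}\,dy .
\]
Extend $|u|$, $|w|$ and $|\DD^*w|$ by zero outside $\Omega_\eps$. On
$\Sigma=\{x\in\Omega_\eps:d\le1\}$ use $|w|\le C$. Iterating the inequality, we
find
\begin{equation}\label{conv}
|w|\le G*\big(|\DD^*w|+\mathbf 1_\Sigma\big),\qquad\int e^{|x|/10}\,dG(x)\le C .
\end{equation}
Here $G=C\sum_{l\ge0}e^{-l/8}\sigma^{*l}*(\delta_0+|x|^{-1}\mathbf 1_{\{|x|<1\}})$,
with $\sigma$ the uniform probability measure on the unit circle.

\emph{Step 2: a weighted $L^4$ estimate.}
Let $x_0\in\Omega_\eps$ and $\chi=e^{-\delta|x-x_0|}$, with
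$0<\delta\le\frac1{10}$. Put
\[
V_-=[-V_*]_+,\qquad Y=[V_*]_++|V-V_*|,\qquad\Xi=V_-|u|^2+|u|^4 .
\]
Then $-V\ge V_--Y$ and $|V|\le V_-+Y$. The integrals of $\chi$ over $\Sigma$ and
over $\partial\Omega_\eps$ are at most $C_\delta e^{-\delta d(x_0)/2}$. Multiply
the first equation in \eqref{system} by $\chi\bar u$, integrate by parts, and
drop $\int\chi|w|^2\ge0$. This gives
\[
\int_{\Omega_\eps}\chi\Big(\frac14\Xi-CY^2\Big)
\le\int_{\Omega_\eps}\chi\big(\lambda'|u|^4-V|u|^2\big)
\le\delta\int_{\Omega_\eps}\chi|u||w|+C_\delta e^{-\delta d(x_0)/2}.
\]
By \eqref{system} and Young's inequality,
\[
|u(x)|\,|\DD^*w(y)|\le C\big(\Xi(x)+\Xi(y)+Y(y)^2\big).
\]
Since $\chi(x)\le e^{|x-y|/10}\chi(y)$, it follows from \eqref{conv} that
\[
\int_{\Omega_\eps}\chi|u||w|\le C\int_{\Omega_\eps}\chi(\Xi+Y^2)+C_\delta e^{-\delta d(x_0)/2},
\]
where $C$ does not depend on $\delta$. Fix $\delta$ so small that the term
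$C\delta\int\chi\Xi$ can be absorbed. If $d(x_0)>1$, interior elliptic estimates
in the gauge of Step~1 bound $|u(x_0)|+|\nabla_au(x_0)|$ by the $L^4$ norm of
$u$ on the unit disc around $x_0$. Hence
\begin{equation}\label{step2}
|u(x_0)|^4+|\nabla_au(x_0)|^4\le C\int_{\Omega_\eps}\chi Y^2+Ce^{-\delta d(x_0)/2}.
\end{equation}
If $d(x_0)\le1$, this holds by \eqref{apriori}.

\emph{Step 3: closing the estimate.}
Fix $t_0<\dist(x_*,\partial\Omega)$ smaller than the width of a tubular
neighborhood of $\partial\Omega$. Let $\bar d=\min(d,t_0/\eps)$, so that
$d/C\le\bar d\le d$. Put
\[
\Theta=[V_*]_++e^{-\delta\bar d/4},\qquad
M=\sup_{\Omega_\eps}\frac{|u|^2+|\nabla_au|^2}\Theta<\infty .
\]
Join $x$ to $x_*/\eps$ by an inward normal segment followed by a path in
$\{d\ge t_0/\eps\}$, with total length at most $C/\eps$. Integrating
$|\nabla V|\le C\eps^2M\Theta$ along this path gives
\begin{equation}\label{osc}
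|V(x)-V_*|\le C\eps M\Theta(x),\qquad|V(x)-V_*|\le CM\big(\eps[V_*]_++\eps^2\big).
\end{equation}
Thus $Y\le(1+C\eps M)\Theta$. Also
$\Theta(x)^2\le e^{\delta|x-x_0|/2}\Theta(x_0)^2$. So \eqref{step2} yields
$M\le C(1+\eps M)$, and hence $M\le C$. This proves \eqref{dec1}.

On $\partial\Omega_\eps$ we have $V=\gamma+O(\eps^2)$, so the second bound in
\eqref{osc} gives \eqref{dec2}. Finally,
$|\DD^*w|\le C[V_*]_+^{3/2}+Ce^{-d/C}$ by \eqref{system} and \eqref{dec1}.
Inserting this in \eqref{conv} gives \eqref{dec3}.
\end{proof}

\section{Upper bound of the energy}\label{sec-ub}

In Sections~\ref{sec-ub}--\ref{sec-proofs} we assume
$\lambda_0\le\lambda\le1+\gamma_0$, and we write
\[
E_{\rm s}=e_0L+2\pi e_1+\eps\Big(e_2\int_{\partial\Omega}k^2-e_3|\partial\Omega|\Big),\qquad
E_{\rm b}=-E_2|\Omega|[\kappa-H]_+^2 .
\]

\begin{prop}\label{prop-ub}
$C_0(\kappa,H)\le E_{\rm s}+E_{\rm b}+4\pi^2mL^{-1}\dist(N,\Z)^2+Cr$.
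\end{prop}

\subsection{Boundary configuration}

\subsubsection{Boundary coordinates}
Let $s\in\R/L\Z$ be the counterclockwise arc length on $\partial\Omega_\eps$, and
let $t=d(x)$. In $\{d\le2T\}$ we have $dx=g\,ds\,dt$, where
\[
g=1-c(s)t,\qquad c(s)=\eps k(\eps s),\qquad\int_0^Lc\,ds=2\pi,\qquad|c'|+|c''|\le C\eps^2 .
\]
Let $(\tb,\nu)$ be the associated direct orthonormal frame. Then
\[
\nabla^\perp F=-\partial_tF\,\tb+g^{-1}\partial_sF\,\nu,\qquad
\curl(Z_1\tb+Z_2\nu)=g^{-1}\big(\partial_sZ_2-\partial_t(gZ_1)\big).
\]
We call $S=\{0<d<T\}$ the layer and $\Omega'=\{d>T\}$ the bulk, and we put
\[
\mathcal S(u)=\int_S\mathfrak e(u)+\int_{\{t=T\}}j_a(u)\cdot\tb,\qquad
\mathcal M'=\eps^{-2}\int_{\Omega_\eps}\Big(B-1+\frac{\eps^2}2F_0(t)\mathbf 1_S\Big)^2 .
\]

Let $a$ be any potential with
\begin{equation}\label{hypa}
|B-1|\le C\eps^2t\quad\text{in }S,
\end{equation}
and let $\Phi=\int_{\Omega_\eps}B$ be its flux. After a single-valued gauge
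transformation in $S$ we may assume
\[
a=g^{-1}\Big(\frac\Phi L-\int_0^tBg\,dt'\Big)\tb ,
\]
because both sides have the same curl and the same circulation on
$\partial\Omega_\eps$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{flux}
\big|\Phi-\eps^{-2}|\Omega|\big|\le C\big(\eps+\sqrt{\mathcal M'}\big).
\end{equation}

\subsubsection{The test configuration}
For $n\in\Z$ define $\beta$ by
\begin{equation}\label{beta}
L\beta=\Phi-\xi_0L-2\pi\xi_1-2\pi n=2\pi(N-n)+\Phi-\eps^{-2}|\Omega| .
\end{equation}
We only use integers $n$ with $|\beta|\le C\eps$. Put $\eta(s)=\xi_1c(s)+\beta$
and
\[
\rho=f(t)+c(s)f_1(t)+\eta(s)f_2(t),\qquad
\varphi(s)=\int_0^s\Big(\frac\Phi L-\xi_0-\eta\Big)ds',\qquad u_n=\rho e^{i\varphi}.
\]
By \eqref{beta}, $e^{i\varphi}$ is single valued and has degree $n$. We have
$\partial_t\rho=0$ at $t=0$. By Lemma~\ref{lem-1D} and \eqref{corr}, for
$0\le t\le t'\le2T$,
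\[
\rho=f\,(1+\tO(\eps))>0,\qquad|\nabla\rho|+|\nabla^2\rho|\lesssim\rho,\qquad
\rho(s,t')\le C\rho(s,t).
\]
Also $\rho=O(\eps^\infty)$ for $t\ge T-1$. In $S$ we have
$e^{-i\varphi}\nabla_ae^{i\varphi}=\nabla+i(\alpha+b)\tb$, where
\[
\alpha=g^{-1}\Big(t-\frac{ct^2}2-\xi_0-\eta\Big),\qquad
b=g^{-1}\int_0^t(B-1)g\,dt'=O(\eps^2t^2).
\]

\begin{lem}\label{lem-ansatz}
For $t\le2T$, both
\[
\mathcal R_0=-g^{-1}\partial_t(g\partial_t\rho)+(\alpha^2-\lambda+\lambda\rho^2)\rho
\quad\text{and}\quad
\mathcal R=-\Delta\rho+(\alpha^2-\lambda+\lambda\rho^2)\rho
\]
are $\tO(\eps^2\rho)$. Moreover,
\begin{gather}
\int_0^T\alpha\rho^2dt=-m\beta+O(\eps^2),\label{current}\\
\mathcal S(u_n)+\mathcal M=E_{\rm s}+mL\beta^2+\mathcal M'+O(\eps^2).\label{ansatz}
\end{gather}
\end{lem}

\begin{proof}
We expand in $(c,\eta)=O(\eps)$. By \eqref{corr}, the Taylor remainders carry
only polynomial factors in $t$, which are integrable against $f^2$. Write
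$y=cf_1+\eta f_2$ and $h=ch_1+\eta h_2$, so that $\mathcal Ly=h$.

To first order, $\alpha=t-\xi_0+cP-\eta$. The term of order zero in
$\mathcal R_0$ vanishes by \eqref{ode}. The term of order one is
$\mathcal Ly+cf'+2(t-\xi_0)(cP-\eta)f=\mathcal Ly-h=0$. The tangential
derivatives of $\rho$ are $\tO(\eps^2\rho)$. This proves the first assertion.

Since $\int(t-\xi_0)f^2=0$, the integral in \eqref{current} is, up to
$O(\eps^2)$,
\[
\int_0^\infty\big((cP-\eta)f^2+h_2y\big)dt=-\tfrac12\partial_\eta q(c,\eta)=-m\beta .
\]

To second order,
$g\alpha^2=(t-\xi_0)^2-(2\eta+c\xi_0t)(t-\xi_0)+(\eta-cP)^2$. Using \eqref{ode}
to integrate by parts, we obtain
\begin{multline*}
\int_0^T\Big((\partial_t\rho)^2+\alpha^2\rho^2-\lambda\rho^2+\frac\lambda2\rho^4\Big)g\,dt\\
=e_0+ce_1+\int_0^\infty\big(y\mathcal Ly-2hy+(\eta-cP)^2f^2\big)dt+O(\eps^3).
\end{multline*}
The last integral is $q(c,\eta)=e_2c^2+m\beta^2$. Now integrate in $s$. The terms
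of $\mathcal S(u_n)$ containing $(\partial_s\rho)^2$ or $b^2$ are $O(\eps^3)$, and
the boundary term is $O(\eps^\infty)$. For the term linear in $b$, we use
$2\alpha\rho^2=-F_0'+O(\eps(1+t)^Cf^2)$ and $\partial_t(gb)=(B-1)g$. These give
\[
\int_S2\alpha b\rho^2dx=\int_SF_0(B-1)\,dx+O(\eps^2).
\]
Finally,
\[
\mathcal M+\int_SF_0(B-1)=\mathcal M'-\frac{\eps^2}4\int_SF_0^2
=\mathcal M'-\eps e_3|\partial\Omega|+O(\eps^2).\qedhere
\]
\end{proof}

Let $\zeta(t)$ be a cut-off with bounded derivative, equal to $1$ for $t\le T-1$
and to $0$ for $t\ge T$. Then
\begin{equation}\label{cut}
\mathcal E(\zeta u_n,a)=\mathcal S(u_n)+\mathcal M+O(\eps^\infty).
\end{equation}

\subsection{Bulk configuration and proof of Proposition~\ref{prop-ub}}
Choose $a\in H^1$ with $B=1-\frac{\eps^2}2F_0\mathbf 1_S$. Then \eqref{hypa}
holds and $\mathcal M'=0$. Let $n$ be an integer nearest to $N$. By
\eqref{flux}, \eqref{beta}, \eqref{ansatz} and \eqref{cut},
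\[
\mathcal E(\zeta u_n,a)=E_{\rm s}+4\pi^2mL^{-1}\dist(N,\Z)^2+O(\eps^2).
\]
This proves the proposition if $\gamma\le0$.

Let $\gamma>0$. The set $\Omega'$ is simply connected and $B=1$ there, so we may
work in the gauge $a=\Ab_0$ in $\Omega'$. Let $U=\{d>2T\}$ and
$p=\Pi(\mathbf 1_Uv_U)$. Lemmas~\ref{lem-exchange} and \ref{lem-ground} give
$\int_{\R^2}W(p)=-E_2|U|+O(L)$. Outside $\{d>T+1\}$, the function $p$ is
$O(\eps^\infty)$ in $L^1\cap L^\infty$. Cut off $\sqrt{\gamma/\lambda}\,p$ between
$d=T$ and $d=T+1$, and add the result to $\zeta u_n$. The supports do not
overlap. Since $\DD_0p=0$, \eqref{bogo} shows that the energy changes by
\[
\frac{\gamma^2}\lambda\int_{\R^2}W(p)+O(\eps^\infty)
=E_{\rm b}+O(\gamma^2LT)+O(\eps^\infty)=E_{\rm b}+O(r).\qquad\qed
\]

\section{Lower bound of the energy}\label{sec-lb}

\subsection{Splitting of the energy}
For $U\subset\Omega'$ put
\[
\mathcal B(U)=\int_U\Big(|\DD u|^2+(B-\lambda)|u|^2+\frac\lambda2|u|^4\Big).
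\]
By \eqref{bogo} and Stokes' formula, the energy splits with no localization
error:
\begin{equation}\label{split}
\mathcal E(u,a)=\mathcal S(u)+\mathcal B(\Omega')+\mathcal M .
\end{equation}

\subsection{Estimating the boundary energy}
In this subsection $(u,a)$ need not be a critical point. We assume that it is
smooth on $\overline S$, that \eqref{hypa} holds, and that
\begin{equation}\label{hypu}
|u|^2+|\nabla_au|^2\le C\big([\gamma+C\eps^2]_++e^{-t/C}\big)\quad\text{in }S .
\end{equation}
Critical points satisfy these conditions by \eqref{apriori} and
Proposition~\ref{prop-decay}. Fix $n$ with $|\beta|\le C\eps$ and write
$u=u_nv$. Fix a smooth nondecreasing function $\chi(t)$ with $\chi(0)=0$ and
$\chi=1$ on $[1,\infty)$. Put
\begin{gather*}
X=\int_S\Big(\rho^2|\bar\partial v|^2+(|u|^2-\rho^2)^2\Big)+\int_{\{t<1\}}|\nabla v|^2,\\
\mathcal J=\int_S\chi'\,\tb\cdot j(v)=\int_0^1\chi'(t)\int_0^L{\rm Im}(\bar v\,\partial_sv)\,ds\,dt .
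\end{gather*}

\begin{prop}\label{prop-surf}
Under these assumptions,
\begin{equation}\label{surf}
\mathcal S(u)\ge\mathcal S(u_n)+C^{-1}X-2m\beta\mathcal J-\tO(\mu^2L).
\end{equation}
In particular,
\begin{equation}\label{surf2}
\mathcal S(u)\ge\mathcal S(u_n)+C^{-1}X-C(\eps+r).
\end{equation}
\end{prop}

The substitution $u=u_nv$ goes back to Lassoued and Mironescu \cite{LM}. The
integration by parts against a potential function is that of \cite{CR1,CR2}.
Here the cost function may be negative. We show that its negative part is
$\tO(\mu\rho^2)$, and we control its effect by the following lemma.

\begin{lem}\label{lem-current}
If $Z$ is a $C^1$ vector field on $\overline S$ with
$|Z|+|\curl Z|\lesssim\rho^2$, then
\[
\Big|\int_SZ\cdot j(v)\Big|+\int_S\rho^2|\nabla v|^2\lesssim\sqrt{LX}+\mu L .
\]
\end{lem}

\begin{proof}
By \eqref{hypu}, $\rho^2|\nabla v|^2\lesssim\mu+e^{-t/C}$. Hence $X\lesssim L$,
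and $|u|^2+\rho^2|j(v)|\lesssim\mu$ on $\{t=T\}$.

Since $v$ is bounded on $\{t<1\}$, the field $(1-\chi)Z$ contributes
$\tO(\sqrt{LX})$. For the field $\chi Z$, use \eqref{bogo} in the form
\[
j(v)=\tfrac12\nabla^\perp(|v|^2-1)+O(|v||\bar\partial v|),
\]
and integrate the first term by parts. There is no boundary term at $t=0$, so
\[
\Big|\int_S\chi Z\cdot j(v)\Big|\lesssim
\int_S\Big(\big||u|^2-\rho^2\big|+|u|\,\rho|\bar\partial v|\Big)+\mu L
\lesssim\sqrt{LX}+\mu L .
\]

Next, $|\nabla v|^2=|\bar\partial v|^2+\curl j(v)$ gives
\[
\int_S\chi\rho^2|\nabla v|^2=\int_S\chi\rho^2|\bar\partial v|^2
-\int_S\nabla^\perp(\chi\rho^2)\cdot j(v)+\tO(\mu L).
\]
Apply the first part to $Z=\nabla^\perp(\chi\rho^2)$, and use
$X\lesssim\sqrt{LX}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-surf}]
\emph{Step 1: the cost function.}
Define
\[
\omega=\partial_t\rho+\alpha\rho,\qquad
F(s,t)=\rho(s,T)^2+2\int_t^T\alpha\rho^2dt',\qquad
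K=\rho^2-F=-2\int_t^T\rho\,\omega\,dt' .
\]
Since $\partial_t(g\alpha)=g$, we have for $t\le2T$
\[
(-\partial_t+\alpha)(g\omega)=g\big((\gamma-\lambda\rho^2)\rho+\mathcal R_0\big).
\]
Integrate this equation backwards from $2T$. As $\alpha\ge t-C$, the propagator
satisfies $0<\exp(-\int_t^{t'}\alpha)\le Ce^{-(t'-t)}$. For $t\le T$, the value
at $2T$ therefore contributes $O(\eps^\infty)\rho(s,t)$. By
Lemma~\ref{lem-ansatz} we obtain
\begin{equation}\label{cost}
[\omega]_+\lesssim\mu\rho\ \text{ and }\ [-K]_+\lesssim\mu\rho^2\ \text{ in }S,\qquad
|\omega|\lesssim(|\gamma|+\eps^2)\rho\ \text{ on }\{t=T\}.
\end{equation}

By \eqref{current}, $F(s,0)=-2m\beta+O(\eps^2)$. Put
$\widetilde F=F-F(s,0)(1-\chi)$, which vanishes at $t=0$ and equals $\rho^2$ at
$t=T$. Then
\begin{equation}\label{stream}
2\alpha\rho^2\tb=\nabla^\perp\widetilde F-2m\beta\chi'\tb+Z,\qquad
Z=\big(F(s,0)+2m\beta\big)\chi'\tb-g^{-1}\partial_s\widetilde F\,\nu .
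\end{equation}
Since $\widetilde F$ depends on $s$ only through $c(s)$, we have
$|Z|+|\curl Z|\lesssim\eps^2\rho^2$.

\emph{Step 2: the energy identity.}
Insert $u=u_nv$ in $\mathcal S$ and integrate
$\nabla\rho\cdot\nabla(\rho(|v|^2-1))$ by parts. With
$j_a(u)=(\alpha+b)|u|^2\tb+\rho^2j(v)$, we find
\begin{align*}
\mathcal S(u)-\mathcal S(u_n)={}&\int_S\Big(\rho^2|\nabla v|^2+2\alpha\rho^2\tb\cdot j(v)
+\frac\lambda2(|u|^2-\rho^2)^2\Big)+\int_{\{t=T\}}\rho^2j(v)\cdot\tb\\
&+\int_S\Big(\Big(\frac{\mathcal R}\rho+2\alpha b+b^2\Big)(|u|^2-\rho^2)
+2b\rho^2\tb\cdot j(v)\Big)\\
&+\int_{\{t=T\}}\Big(\frac\omega\rho+b\Big)(|u|^2-\rho^2).
\end{align*}
The second line is $\tO(\mu\sqrt{LX}+\mu^2L)$ by Lemmas~\ref{lem-ansatz} and
\ref{lem-current}. The third line is $\tO(\mu^2L)$ by \eqref{hypu} and
\eqref{cost}, since $(|\gamma|+\eps^2)[\gamma+C\eps^2]_+\le C\mu^2$.

In the first line we insert \eqref{stream} and use
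\[
\int_S\nabla^\perp\widetilde F\cdot j(v)
=-\int_S\widetilde F\curl j(v)-\int_{\{t=T\}}\rho^2j(v)\cdot\tb .
\]
The integrals over $\{t=T\}$ cancel, and Lemma~\ref{lem-current} controls the
term with $Z$. Thus
\begin{multline*}
\mathcal S(u)-\mathcal S(u_n)=\int_S\Big((\rho^2-\widetilde F)|\nabla v|^2
+\widetilde F|\bar\partial v|^2+\frac\lambda2(|u|^2-\rho^2)^2\Big)\\
-2m\beta\mathcal J+\tO\big(\mu\sqrt{LX}+\mu^2L\big).
\end{multline*}

\emph{Step 3: coercivity.}
Recall that $|\bar\partial v|^2\le2|\nabla v|^2$. For $t\le1$ we have
$\rho^2=f^2+O(\eps)$ and $\widetilde F=F_0+O(\eps)$. By Lemma~\ref{lem-1D}, the
two gradient terms add up to at least $C^{-1}|\nabla v|^2$ there.

For $t\ge1$ we have $\widetilde F=F$. The function $F(s,\cdot)$ first increases
and then decreases, and it is positive at $t=1$ and at $t=T$. So $F\ge0$ for
$1\le t\le T$, and
\[
K|\nabla v|^2+F|\bar\partial v|^2\ge\tfrac12\rho^2|\bar\partial v|^2-[-K]_+|\nabla v|^2 .
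\]
By \eqref{cost} and Lemma~\ref{lem-current}, the integral of the last term is
$\tO(\mu\sqrt{LX}+\mu^2L)$. Young's inequality now gives \eqref{surf}. Finally
$|\beta\mathcal J|\le C\eps\sqrt{LX}\le C\sqrt{\eps X}$, which gives
\eqref{surf2}.
\end{proof}

\subsection{Estimating the bulk energy}

\begin{prop}\label{prop-bulk}
Let $(u,a)$ be a critical point. Let $U\subset\Omega'$ be open with piecewise
smooth boundary and $|\partial U|\le CL$. Then
\[
\mathcal B(U)\ge-E_2\,\eps^2|U|\,[\kappa-H]_+^2-\tfrac14\mathcal M'-Cr .
\]
\end{prop}

\begin{proof}
In $\Omega'$ we have $|u|^2\le C\mu$ and
$|B-1||u|^2\le\frac14\eps^{-2}(B-1)^2+\eps^2|u|^4$. Hence
\[
\mathcal B(U)\ge\int_U\Big(\frac\lambda2|u|^4-\gamma|u|^2\Big)-\tfrac14\mathcal M'-C\mu^2 .
\]
If $\gamma\le\eps^2$, the integral is at least $-C\gamma_+^2|U|\ge-C\eps^2$, and
we are done.

If $\gamma>\eps^2$, the integral is $\frac{\gamma^2}\lambda\int_UW(v)$ with
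$v=\sqrt{\lambda/\gamma}\,u$. By Proposition~\ref{prop-decay}, $|v|\le C$ and
$|\DD v|\le C\gamma$ in $\Omega'$. Choose the gauge $a=\Ab_0+\nabla^\perp\phi$,
where $\Delta\phi=B-1$ in $\Omega_\eps$ and $\phi=0$ on $\partial\Omega_\eps$.
Poincar\'e's inequality and \eqref{dec2} give
\[
\|\nabla\phi\|_1\le C\eps^{-1}\|\nabla\phi\|_2\le C\eps^{-2}\|B-1\|_2
\le C(L+\gamma\eps^{-2}).
\]
So $\int_U|\DD_0v|\le C(L+\gamma\eps^{-2})$. We conclude by \eqref{Ablow}, since
$\gamma^2(L+\gamma\eps^{-2})\le Cr$.
\end{proof}

\section{Proof of the energy estimates}\label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{thm-energy}]
Let $(u,a)$ be a minimizer. We apply Proposition~\ref{prop-surf} twice.

First choose $n$ with $|\beta|\le\pi/L$. By \eqref{split}, \eqref{surf2},
\eqref{ansatz} and Proposition~\ref{prop-bulk},
\[
C_0(\kappa,H)\ge E_{\rm s}+E_{\rm b}+C^{-1}X+\tfrac34\mathcal M'-C(\eps+r).
\]
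Together with Proposition~\ref{prop-ub}, this proves \eqref{main} when
$r\ge\eps$. In all cases it gives
\begin{equation}\label{first}
X+\mathcal M'\le C(\eps+r).
\end{equation}

Assume now that $r\le\eps$. The function $|u|^2-\rho^2$ has bounded gradient,
and it tends to zero in $L^2(S)$. So it tends to zero uniformly, and
$|u|=f+o(1)$ on $\{t\le1\}$. In particular $|v|\ge\frac12$ there, and the degree
of $v$ on the curves $\{t={\rm const}\}$, $0\le t\le1$, satisfies
\[
|\deg v|\le C\int_{\{t<1\}}|\nabla v|\le C\sqrt{LX}\le C .
\]

We may therefore make the second choice $n=\deg(u,\partial\Omega_\eps)$ and still
have $|\beta|\le C\eps$. From now on $\beta$, $v$, $X$ and $\mathcal J$ refer to
this choice. Again $|v|\ge\frac12$ on $\{t\le1\}$, and now $v$ has degree zero.
That is, $\int_0^L|v|^{-2}{\rm Im}(\bar v\,\partial_sv)\,ds=0$ for $t\le1$.
Subtracting this from the inner integral in $\mathcal J$ gives
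\[
|\mathcal J|\le C\int_{\{t<1\}}\big||v|^2-1\big|\,|\nabla v|\le CX .
\]
The term $2m\beta\mathcal J$ in \eqref{surf} can now be absorbed, and
\begin{equation}\label{second}
\mathcal S(u)\ge\mathcal S(u_n)+C^{-1}X-\tO(\mu^2L).
\end{equation}
By \eqref{flux}, \eqref{beta} and \eqref{first}, $N-n$ is bounded and
\[
mL\beta^2\ge\frac{4\pi^2m}L(N-n)^2-C\eps\big(\eps+\sqrt{\mathcal M'}\big)
\ge\frac{4\pi^2m}L(N-n)^2-\tfrac14\mathcal M'-C\eps^2 .
\]
Combining this with \eqref{split}, \eqref{second}, \eqref{ansatz} and
Proposition~\ref{prop-bulk}, we get
\[
C_0(\kappa,H)\ge E_{\rm s}+E_{\rm b}+\frac{4\pi^2m}L(N-n)^2+\tfrac12\mathcal M'-Cr .
\]
With Proposition~\ref{prop-ub}, this proves \eqref{main}. It also gives
\begin{equation}\label{third}
\frac{4\pi^2m}L\big((N-n)^2-\dist(N,\Z)^2\big)+\tfrac12\mathcal M'\le Cr .
\end{equation}
If $H\ge\kappa-\kappa^{-2/3}$, then $r\le C\eps^2$. So
$(N-n)^2\le\frac14+C\eps$, which is \eqref{degree}.
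\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-local}]
Put $r'=1+\mu L+r$. Then
$r'\le C(1+[\kappa-H]_++\kappa^{-1}[\kappa-H]_+^3)$. Let $D_\eps=\eps^{-1}D$. The
set $\Gamma=\overline{D_\eps}\cap\partial\Omega_\eps$ is a finite union of arcs,
with endpoints $s_i$. Let $S_\Gamma=\{s\in\Gamma,\ 0<t<T\}$.

By transversality, $D_\eps\cap S$ and $S_\Gamma$ differ only within the sets
$\{|s-s_i|\le Ct\}$. Since $|\mathfrak e(u)|\le C(\mu+e^{-t/C})$, the integrals
of $\mathfrak e(u)$ over these two sets differ by $O(r')$.

Take $n$ with $|\beta|\le\pi/L$. Let $\zeta_1(s)$ be a smooth cut-off with bounded
derivative, equal to $1$ on $\Gamma$ and to $0$ at distance at least $1$ from
$\Gamma$. The function $\tilde u=\zeta_1u+(1-\zeta_1)u_n$ satisfies
\eqref{hypu}, so $\mathcal S(\tilde u)\ge\mathcal S(u_n)-Cr'$ by \eqref{surf2}.
The region where $\zeta_1=0$ contributes equally to both sides. The transition
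regions and the integrals over $\{t=T\}$ contribute $O(r')$. Hence
\[
\int_{S_\Gamma}\mathfrak e(u)\ge\int_{S_\Gamma}\mathfrak e(u_n)-Cr'\ge e_0|\Gamma|-Cr' .
\]
For $U=D_\eps\cap\Omega'$, \eqref{bogo} gives
$\int_U\mathfrak e(u)=\mathcal B(U)+O(\mu L)$. By Proposition~\ref{prop-bulk} and
\eqref{first}, we conclude that
\[
\mathcal E(\psi,\Ab;D)\ge e_0\sqrt{\kappa H}\,|\overline D\cap\partial\Omega|
-E_2|D|[\kappa-H]_+^2-Cr' .
\]
The same bound holds for $\Omega\setminus\overline D$. Subtracting it from
\eqref{main} gives the matching upper bound for $D$. The first assertion follows,
because $e_0\sqrt{\kappa H}=-E_1\kappa+O(|\kappa-H|)$.

Multiply the first equation in \eqref{GLeq} by $\bar u$ and integrate over
$D_\eps$. By \eqref{dec1} and transversality, the boundary term is $O(r')$. Also
$\mathcal M\le2\mathcal M'+C\eps\le Cr'$. This gives the second assertion.
\end{proof}

\section{The second critical field}\label{sec-Hc2}

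\subsection{The density in the bulk}

\begin{prop}\label{prop-density}
Consider minimizers with $\frac12\le\lambda\le2$ such that $V_*\to0$ as
$\eps\to0$, and $V_*\ge\eps^l$ for some fixed $l$. Let $Q\subset\{d\ge2T\}$ be
squares of side length $R\to\infty$. Then
\[
\frac1{|Q|}\int_Q|u|^{2j}=(2E_2+o(1))V_*^j,\qquad j=1,2 .
\]
\end{prop}

\begin{proof}
After subdividing and translating, we may assume that $R\le\sqrt T$ and that $Q$
is centered at $0$. The disc $\mathbb B=\{|x|<T\}$ lies in $\Omega'$. Choose the
gauge $a=\Ab_0+\nabla^\perp\phi$ in $\mathbb B$, where $\Delta\phi=B-1$ and
$\phi=0$ on $\partial\mathbb B$. Then $|\phi|+|\nabla\phi|\lesssim\eps$ and
$\DD=e^{-\phi}\DD_0e^\phi$.

Put $v=V_*^{-1/2}u\mathbf 1_{\mathbb B}$. Proposition~\ref{prop-decay} shows that
$\lambda\to1$ and that, uniformly in $\mathbb B$,
\[
|v|\le C,\qquad\DD_0v=o(1),\qquad V=V_*(1+o(1)),\qquad\lambda-B=V_*(1+o(1)).
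\]
By \eqref{Ablow}, $\int_QW(v)\ge-E_2R^2-o(R^2)$.

For the opposite bound, let $p=\Pi(\mathbf 1_Q(v_Q-v))$, with $v_Q$ from
Lemma~\ref{lem-ground}. Then $|p|\le C$ and $\|p\|_1\le CR^2$. On $\{|x|>T/2\}$,
$p$ is $O(\eps^\infty)$ in $L^1\cap L^\infty$. Let
$\zeta_2\in C_c^\infty(\mathbb B)$ equal $1$ on $\{|x|\le T/2\}$ and have bounded
gradient. The function $\tilde u=u+V_*^{1/2}\zeta_2e^{-\phi}p$ satisfies
$\DD\tilde u=\DD u+O(\eps^\infty)$. Minimality, \eqref{bogo} and
Lemma~\ref{lem-exchange} give
\[
0\le\frac{\mathcal E(\tilde u,a)-\mathcal E(u,a)}{V_*^2}
=\int_{\R^2}\big(W(v+p)-W(v)\big)+o(R^2)=-E_2R^2-\int_QW(v)+o(R^2).
\]
Therefore $\int_Q(\frac12|v|^4-|v|^2)=-E_2R^2+o(R^2)$.

Finally, multiply the first equation in \eqref{system} by $\bar u$ and integrate
over $Q$. By \eqref{dec1} and \eqref{dec3},
\[
\Big|\int_Q(V-\lambda'|u|^2)|u|^2\Big|\le\int_Q|w|^2+\int_{\partial Q}|u||w|
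\le C(V_*^3R^2+V_*^2R).
\]
So $\int_Q(|v|^2-|v|^4)=o(R^2)$. The two relations give the result.
\end{proof}

\subsection{The internal field of a minimizer}

\begin{prop}\label{prop-internal}
Let $|\gamma|\le\eps^2T$, and let $n$ be the degree of a minimizer on
$\partial\Omega$. Then
\[
\Hi=H-\frac{2\pi m(1)}{|\partial\Omega|}\,\frac{N-n}{\kappa^2}
+O\big(\kappa^{-1}|\kappa-H|\big)+\tO(\kappa^{-3}).
\]
\end{prop}

\begin{proof}
Here $\mu\lesssim\eps^2$ and $r\le C\eps^2$, so \eqref{second} and \eqref{third}
apply. By \eqref{third}, \eqref{flux} and \eqref{beta},
\begin{equation}\label{beta2}
\beta=2\pi(N-n)/L+O(\eps^2).
\end{equation}
By \eqref{dec1}, $\mathcal B(\Omega')\ge-C\eps^{-2}V_*^2-O(\eps^\infty)$. Compare
$(u,a)$ with $(\zeta u_n,a)$, using \eqref{cut}, \eqref{split} and
\eqref{second}. This gives $X\lesssim\mu^2L+\eps^{-2}V_*^2$, and so
\[
\sqrt{X/L}\lesssim\eps^2+\eps^{-1/2}|V_*| .
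\]
The tangential component of the second equation in \eqref{GLeq} is
\[
\partial_tB=\eps^2\big((\alpha+b)|u|^2+\rho^2\tb\cdot j(v)\big).
\]
Integrate over $0<t<T$ and average in $s$. We use \eqref{current}, the
Cauchy-Schwarz inequality for $|u|^2-\rho^2$, and Lemma~\ref{lem-current} with
$Z=g^{-1}\rho^2\tb$. The result is
\[
\frac1L\int_0^LB(s,T)\,ds=1-m\beta\eps^2+\tO\big(\eps^4+\eps^{3/2}|V_*|\big).
\]
By \eqref{dec1}, $\lambda-B=V_*+O(\eps|V_*|)+O(\eps^\infty)$ on $\{t=T\}$. Hence
\[
V_*=\gamma+m\beta\eps^2+O(\eps|\gamma|)+\tO(\eps^4).
\]
It remains to insert \eqref{beta2} and multiply by $H$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-Hc2} and Corollary~\ref{cor-Hc2}}
Let $\kappa/2\le H\le2\kappa$. Suppose first that
$|\kappa-H|\ge\kappa^{-2}\sqrt{\ln\kappa}$. If $|\gamma|\ge\eps^2T$ we use
\eqref{dec2}. Otherwise we use Proposition~\ref{prop-internal} and
\eqref{degree}. In both cases $\kappa-\Hi=(\kappa-H)(1+o(1))$, and therefore
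\begin{equation}\label{final}
\kappa-\Hi=(H_*-H)(1+o(1)).
\end{equation}

Suppose next that $|\kappa-H|\le\kappa^{-2}\sqrt{\ln\kappa}$. Then
$N(\kappa,H)=N(\kappa,\kappa)+O(\kappa^{-1}\sqrt{\ln\kappa})$. By \eqref{nonres}
and \eqref{degree}, the degree $n$ is the integer nearest to $N(\kappa,\kappa)$.
So $N-n=\vartheta(\kappa)+\tO(\kappa^{-1})$, and
Proposition~\ref{prop-internal} gives
\[
\kappa-\Hi=H_*-H+\tO(\kappa^{-3}).
\]
If the exponent in $\delta_\kappa$ is large enough, \eqref{final} thus holds
whenever $|H-H_*|\ge\delta_\kappa$.

For $H\ge H_*+\delta_\kappa$ we get $\Hi\ge\kappa$, and Theorem~\ref{thm-decay}
gives assertion (1). For $\delta_\kappa\le H_*-H\ll\kappa$ we get
$V_*=\kappa^{-1}(H_*-H)(1+o(1))\ge\eps^5$, and Proposition~\ref{prop-density}
gives assertion (2).

In case (1), every minimizer is normal in the bulk. In case (2), none is, since
$\|\psi\|_{L^\infty(D)}^2\ge E_2\delta_\kappa/\kappa>\kappa^{-2p}$. Hence
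$|H_{C_2}^\pm-H_*|\le\delta_\kappa$ under \eqref{nonres}.

Without \eqref{nonres}, we still have $|N-n|\le\frac12+C\kappa^{-1}$ in
Proposition~\ref{prop-internal}. So if
$|\kappa-H|\ge\pi m(1)|\partial\Omega|^{-1}\kappa^{-2}+\delta_\kappa$, then
$\kappa-\Hi$ has the sign of $\kappa-H$ and modulus at least $\delta_\kappa/2$.
The same argument then gives the first estimate of
Corollary~\ref{cor-Hc2}.\qed

\end{document}
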